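# How much volume can drilling a geodesic add?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bridgeman conjectured that drilling a geodesic of length $\ell$ from a hyperbolic 3-manifold adds at most $\pi\ell$ to its volume. We show that no linear bound holds, in any closed hyperbolic 3-manifold, and we find the true growth. In a fixed closed manifold, almost every closed geodesic adds volume comparable to $\ell^{3/2}$, and none adds more than $\ell^{3/2+o(1)}$. Over all closed manifolds there is a bound depending on $\ell$ alone, and the best such bound grows exponentially.

## 1. Introduction

All manifolds are orientable. A *geodesic link* $\gamma$ in a closed hyperbolic 3-manifold $M$ is a finite disjoint union of simple closed geodesics. Its complement has a complete hyperbolic metric (see [A]). Write $\ell=\ell(\gamma)$ for its length, and put
$$\Delta(M,\gamma)=\operatorname{vol}(M\setminus\gamma)-\operatorname{vol}(M).$$

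### Previous results

Bridgeman [Br] asked how $\Delta$ depends on $\ell$. He conjectured that $\Delta\le\pi\ell$, and proved this for a family built from right-angled ideal polyhedra.

- Agol [A] gave numerical evidence that the constant $\pi$ fails in the Weeks manifold.
- Hodgson and Kerckhoff [HK] gave precise estimates for short geodesics.
- Agol [A] and Agol–Storm–Thurston–Dunfield [AST] bounded $\operatorname{vol}(M\setminus\gamma)$ in terms of $\operatorname{vol}M$, $\ell$ and the radius $R$ of an embedded tube about $\gamma$.
- Viaggi [V] proved $\Delta\le C\ell/R$ for $R<1$. He records that the question of a linear bound is open for long geodesics.
- Luo and Marković [LM] proved that most closed geodesics are simple, with $R\ge\ell^{-3-o(1)}$. With [V], this gives $\Delta\le\ell^{4+o(1)}$ for most geodesics.

To my knowledge, neither a superlinear lower bound nor an upper bound in terms of $\ell$ alone was known.

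### New results

**Theorem A.** There are absolute constants $0<c<C$ with the following property. In every closed hyperbolic 3-manifold $M$, among primitive closed geodesics of length at most $L$, the proportion that are simple and satisfy
$$c\,\frac{\ell(\gamma)^{3/2}}{\sqrt{\operatorname{vol}M}}\ \le\ \Delta(M,\gamma)\ \le\ C\,\frac{\ell(\gamma)^{3/2}}{\sqrt{\operatorname{vol}M}}$$
tends to $1$ as $L\to\infty$.

**Theorem B.** There is an absolute constant $C$ with the following property. Let $\gamma$ be a geodesic link in a closed hyperbolic 3-manifold $M$. Suppose the injectivity radius of $M$ is at least $\varepsilon\in(0,1]$ at every point of $\gamma$. Then
$$\Delta(M,\gamma)\le(\ell/\varepsilon)^{3/2}\exp\!\big(C\sqrt{\log(\ell/\varepsilon)}\big).$$

Thus, in every closed $M$, the largest volume increase from a simple geodesic of length at most $L$ is $L^{3/2+o(1)}$.

**Theorem C.** Let $F(L)$ be the supremum of $\Delta(M,\gamma)$ over all closed hyperbolic 3-manifolds $M$ and all simple closed geodesics of length at most $L$. Then $F(L)$ is finite, and there is $c>0$ such that, as $L\to\infty$,
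$$c\,e^{L/4}\le F(L)\le e^{(3/2+o(1))L}.$$
The lower bound is realized in manifolds of volume less than $2.03$.

I do not determine whether the subpolynomial factor in Theorem B is necessary, or the exact exponential rate in Theorem C.

The exponent $3/2$ has a simple source. The strands of a typical geodesic are about $r=(\operatorname{vol}M/\ell)^{1/2}$ apart, and there are about $\operatorname{vol}(M)/r^3$ regions of size $r$ in which they can tangle. Section 3 shows that each suitably tangled region contributes a definite amount of volume. Sections 4, 5 and 6 prove the three theorems.

## 2. Standard tools

Write $\|X\|$ for simplicial volume, relative to the boundary, and $v_3$ for the volume of the regular ideal tetrahedron.

**(T1)** [Gr, So, Th] For compact 3-manifolds with empty or toral boundary, simplicial volume is multiplicative under finite covers and does not increase under Dehn filling. It is additive under connected sum and under gluing along incompressible tori. If $X$ is hyperbolic, then $v_3\|X\|=\operatorname{vol}X$.

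**(T2)** If such an $X$ carries a metric that is a product near $\partial X$, then
$$v_3\|X\|\le\int_X|\mathrm{Scal}/6|^{3/2}.$$
For closed $X$ with $\|X\|>0$, Perelman's work gives the Yamabe invariant $-6(v_3\|X\|)^{2/3}$ [KL, §93]. By Hölder's inequality, that invariant is at least $-\|\mathrm{Scal}\|_{L^{3/2}}$. The case with boundary follows by doubling. The integral is scale invariant. Its use for drilling is due to Viaggi [V].

**(T3)** Take a geodesic link in a closed hyperbolic or flat 3-manifold, and make it an orbifold locus of order $m\ge2$. The orbifold is developable. Its universal cover, with the lifted path metric, has cone angles $2\pi m$ and is CAT($-1$) or CAT(0) respectively [BH, II.5 and III.$\mathcal G$]. In the first case the orbifold admits a hyperbolic structure by the orbifold theorem [BLP], so its group is residually finite.

**(T4)** [H] A finite disjoint union of closed geodesics in a flat 3-torus has hyperbolic complement if their directions are pairwise nonparallel and span $\mathbb R^3$.

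## 3. A local lower bound

The next lemma is a coarse analogue of the theorem of Connell and Wang [CW] that, in nonpositive curvature, one negatively curved point forces positive simplicial volume. Summing local cocycles over projections is an idea from [FPS]. Perturbing projections so that they agree exactly is an idea from [BBFS].

**Lemma 3.1.** For every $\lambda\ge1$ there is $R>0$ with the following property. Let $X=Y/\Gamma$ be a closed oriented 3-manifold whose universal cover $Y$ has an invariant CAT(0) metric. Let $\mathcal Z\subset Y$ be an invariant set whose points are pairwise at least $10R$ apart. Suppose that for each $z\in\mathcal Z$ there is a topological embedding $h_z:\bar B(z,4R)\to\mathbb H^3$ with
$$\lambda^{-1}d(x,y)-\lambda\le d(h_zx,h_zy)\le\lambda d(x,y)+\lambda .$$
Then $\|X\|\ge|\mathcal Z/\Gamma|/5$.

*Proof.* The balls $\bar B(z,4R)$ are convex and embed quasi-isometrically in $\mathbb H^3$. Their triangles are therefore $\delta$-thin, in the tripod sense, for some $\delta=\delta(\lambda)\ge1$. Put $R=100\lambda^2\delta$. Let $\pi_z:Y\to\bar B(z,R)$ be the radial projection, which is 1-Lipschitz, and set $d_z(x,y)=d(\pi_zx,\pi_zy)$. All choices below are made for one $z$ in each orbit and then translated.

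*Step 1: a Behrstock inequality.* For distinct $z,w\in\mathcal Z$ and any $x\in Y$,
$$d(x,w)\le d(x,z)\ \Longrightarrow\ d_z(x,w)\le\delta. \tag{1}$$
Indeed, $x$ and $w$ are at least $5R$ from $z$, and the Euclidean comparison angle at $z$ is at most $\pi/2$. So the points of $[z,x]$ and $[z,w]$ at distance $4R$ from $z$ are at most $4\sqrt2R$ apart. Their Gromov product at $z$ exceeds $R$, and thinness gives (1). In particular,
$$\min\{d_z(x,w),\,d_w(x,z)\}\le\delta. \tag{2}$$

*Step 2: modified projections.* Fix $z$. For $w\in\mathcal Z\setminus\{z\}$, define the *shadow*
$$S_z(w)=\{x\in Y:d_w(x,z)>4\delta\}.$$
Call a finite set $W\subset\mathcal Z\setminus\{z\}$ *connected* if the intersection graph of its shadows is connected. Let $U(W)$ be the union of those shadows.

We claim that if $W$ is connected and $w\in W$ is closest to $z$, then
$$d_w(x,z)>2\delta\quad\text{for all }x\in U(W). \tag{3}$$
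Induct on $|W|$. The claim is clear on $S_z(w)$. Let $W'$ be a component of $W\setminus\{w\}$, and let $w'\in W'$ be closest to $z$. By (1), $d_{w'}(z,w)\le\delta$. For $x\in U(W')$, induction then gives $d_{w'}(x,w)>\delta$, so $d_w(x,w')\le\delta$ by (2). Thus $U(W')$ has $d_w$-diameter at most $2\delta$. It meets $S_z(w)$, and (3) follows.

By (2) and (3), $U(W)$ has $d_z$-diameter at most $2\delta$. Consider the equivalence relation on $Y$ generated by lying in a common shadow $S_z(w)$. Choose a representative $\bar x$ of the class of $x$, and put $p_z(x)=\pi_z(\bar x)$. Then:

- $d(p_zx,\pi_zx)\le2\delta$ for all $x$;
- $p_z$ is constant on each shadow $S_z(w)$;
- $p_z$ is the identity on $\bar B(z,R)$, which meets no shadow by (1).

*Step 3: a bounded cocycle.* We may assume that $h_z$ preserves orientation. Choose a nonnegative smooth 3-form $\omega_z$ of integral one, compactly supported in $h_z(B(z,1))\cap B(h_zz,1)$. Define
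$$c_z(x_0,\dots,x_3)=\int_{[h_zp_zx_0,\dots,h_zp_zx_3]}\omega_z ,$$
where the brackets denote the oriented geodesic simplex. This is a cocycle with $|c_z|\le1$. It vanishes if two of the points $p_zx_i$ coincide.

Fix $x_0,\dots,x_3$. We show that $c_z\ne0$ for at most five $z$. Call such a $z$ *narrow* if $d_z(x_i,x_j)\le16\delta$ for all $i,j$, and *wide* otherwise.

If $z$ is narrow, the geodesic simplex has diameter at most $20\lambda\delta+\lambda$ and meets the support of $\omega_z$. It follows that $d(\pi_zx_i,z)\le25\lambda^2\delta=R/4$. Hence every $x_i$ lies in $\bar B(z,R/4)$, and at most one $z$ is narrow.

Suppose $z\ne w$ are both wide. Since $c_z\ne0$, at most one $x_i$ lies in $S_z(w)$. So three of the four points are within $d_w$-distance $4\delta$ of $z$. Since $w$ is wide, the fourth, $x_{i(w)}$, satisfies $d_w(x_{i(w)},z)>12\delta$. It is the only one of the four at $d_w$-distance greater than $8\delta$ from all the others. So $i(w)$ depends on $w$ alone. Symmetrically, $d_z(x_{i(z)},w)>12\delta$. By (2), $i(z)\ne i(w)$. Hence at most four points are wide.

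Thus $c=\sum_zc_z$ is an invariant cocycle with $|c|\le5$. Evaluating it on the vertices of lifted simplices gives a singular cocycle on $X$.

*Step 4: evaluation.* Use a very fine triangulation of $X$, lifted to $Y$. Then
$$\langle c,[X]\rangle=\sum_{z\in\mathcal Z/\Gamma}\ \sum_{\sigma\subset Y}c_z(\sigma).$$
No point is wide for a small simplex, so only simplices in $\bar B(z,R/4)$ contribute to the inner sum. On the simplices contained in $\bar B(z,R)$, the straightening of $h_z$ is uniformly close to $h_z$. It therefore has degree one over the support of $\omega_z$. Each inner sum equals $1$, and $|\mathcal Z/\Gamma|\le5\|X\|$. ∎

A *rod system* $\mathcal R\subset\mathbb R^3$ is the preimage of a geodesic link with hyperbolic complement in a flat 3-torus. We assume $0\notin\mathcal R$.

Let $\tilde\gamma\subset\mathbb H^3$ be the preimage of a geodesic link $\gamma\subset M$. Call $x\in\mathbb H^3$ an $(\mathcal R,T,r)$-*site* if there is a map $\phi$ from the Euclidean ball $B(0,T)$ to $\mathbb H^3$ with
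$$\phi(0)=x,\qquad\phi^{-1}(\tilde\gamma)=\mathcal R\cap B(0,T),\qquad \tfrac r2|p-q|\le d(\phi p,\phi q)\le2r|p-q|.$$

It suffices to have a chart on a slightly larger ball that is $3/2$-bilipschitz after rescaling by $1/r$, and in which $\tilde\gamma$ is sufficiently $C^1$-close to $\mathcal R$. One then corrects the chart by a diffeomorphism close to the identity.

**Proposition 3.2.** For each rod system $\mathcal R$ there are $T,c>0$ with the following property. Let $\gamma$ be a geodesic link in a closed hyperbolic 3-manifold $M$, and let $r>0$. If $S$ is a $\pi_1M$-invariant, $r/2$-separated set of $(\mathcal R,T,r)$-sites, then
$$\operatorname{vol}(M\setminus\gamma)\ge c\,|S/\pi_1M|.$$

*Proof.* By Thurston's hyperbolic Dehn surgery theorem [Th], we can fix $m\geq 2$ so that the torus, with order $m$ along the rods, is a hyperbolic orbifold. Let $E$ be its universal cover with the lifted *Euclidean* path metric. This space is CAT(0) by (T3). The hyperbolic structure gives an equivariant homeomorphism $h:E\to\mathbb H^3$, which is a quasi-isometry by cocompactness.

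Let $Y$ be the universal cover of $M$ with order $m$ along $\gamma$, and let $\Gamma$ be its deck group. Scale the lifted metric by $1/r$. Then $Y$ is CAT(0), and it is a branched cover of $\mathbb H^3$. Let $\tilde S\subset Y$ be the preimage of $S$.

Let $z\in\tilde S$ lie over a site $x$ with chart $\phi$. By invariance of domain, the image of $\phi$ contains $B(x,rT/2)$. The ball $B_Y(z,T/2)$ is simply connected and the branching orders agree. So $\phi^{-1}$ lifts to a map $\psi:B_Y(z,T/2)\to E$. Likewise $\phi$ lifts to a map $B_E(\psi z,T)\to Y$, which is a left inverse of $\psi$. Both balls are convex, so both lifts are 2-Lipschitz. Thus $\psi$ is a 2-bilipschitz embedding.

The maps $h_z=h\circ\psi$ therefore satisfy the inequalities of Lemma 3.1, with $\lambda$ depending only on $\mathcal R$. Take the corresponding $R$, and put $T=22R$.

Distinct points of $\tilde S$ are at least $\min\{1/2,d(0,\mathcal R)\}$ apart. Applying $\psi$ and packing in $E$, we see that at most $C_0=C_0(\mathcal R)$ of them lie within $10R$ of any given one.

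By (T3), $\Gamma$ has a subgroup $\Gamma'$ of finite index $n$ whose nontrivial elements move every point more than $10R$. The image of $\tilde S$ in the manifold $X=Y/\Gamma'$ has $n|S/\pi_1M|$ points. A maximal $10R$-separated subset contains at least a fraction $1/C_0$ of them. Lemma 3.1 gives
$$\|X\|\ge \frac{n\,|S/\pi_1M|}{5C_0}.$$
Finally, $X$ is a Dehn filling of an $n$-fold cover of $M\setminus\gamma$. So $v_3\|X\|\le n\operatorname{vol}(M\setminus\gamma)$ by (T1). ∎

## 4. Typical geodesics: proof of Theorem A

Fix $M$. It suffices to treat a uniformly random oriented primitive closed geodesic $\gamma$ with length in $(L-1,L]$. Put
$$r=\sqrt{\operatorname{vol}(M)/L},\qquad\tau=(\log L)^2,\qquad I=[\tau,L-\tau].$$
We must show that, with probability tending to one, $\gamma$ is simple and $\Delta$ is comparable to $\operatorname{vol}(M)/r^3$. Constants in §§4.1–4.2 may depend on $M$.

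Let $g_t$ be the geodesic flow, $\mu$ the Liouville probability measure, and $v(t)$ the base point of $g_tv$. For $x\in M$, let $\rho(x)$ be the minimum of $r$ and the distance from a lift of $x$ to the *second* nearest lift of $\gamma$. The function $\rho$ is 1-Lipschitz.

### 4.1. Comparison with Liouville measure

This step adapts the Bowen ball argument of [LM]. Fix a small $\varepsilon_0>0$. Choose a unit tangent vector $w$ of $\gamma$ uniformly. Then choose $v$ according to $\mu$, conditioned on
$$d(g_tv,g_tw)<\varepsilon_0\qquad(0\le t\le L).$$

*The law of $v$ is at most $C\mu$.* The conditioning set has measure at least $ce^{-2L}$. By the prime geodesic theorem, there are at least $ce^{2L}/L$ choices of $\gamma$. So it suffices to show that, given $v$, the admissible $w$ form a set of bounded total length. In $\mathbb H^3$, such a $w$ is tangent to the axis of a deck transformation carrying $v(0)$ to within distance $2$ of $v(L)$. There are boundedly many such transformations, and each confines $w$ to an interval of length $2\varepsilon_0$.

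By hyperbolic geometry, the orbits of $v$ and $w$ are $O(e^{-\tau})$-close during $I$, after a bounded time shift.

We also need a recurrence estimate. Let $x,y\in M$, let $u\ge u_0>0$, and let $s$ be small. For $v$ uniform in $T^1_xM$,
$$\int_u^{u+1}\Pr\big(d(v(t),y)\le s\big)\,dt\le C(u_0)\,s^3. \tag{4}$$
Indeed, $O(e^{2u})$ lifts of $B(y,s)$ are relevant, each has volume $O(s^3)$, and the Jacobian of polar coordinates is at least $c(u_0)e^{2u}$.

Let $\Pi_s$ be the measure of the set of parameter pairs $(t,t')$ on $\gamma$ that are at least $\operatorname{inj}M$ apart and satisfy $d(\gamma(t),\gamma(t'))\le s$. Since $w$ is uniform, any given pair falls in the part shadowed during $I$ with probability at least $1/2$. The density bound and (4) give
$$\mathbb E\,\Pi_s\le CL^2s^3\qquad(L^{-3}\le s\le4r).$$

If $\rho(x)\le s<r$, then pairs of total measure at least $s^2$, counted by $\Pi_{4s}$, have both their points in $B(x,2s)$. Markov's inequality, and integration over $x$, give respectively
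$$\Pr(\min\rho\le L^{-3})=O(1/L),\qquad \mathbb E\operatorname{vol}\{\rho\le s\}\le C(s/r)^4\quad(L^{-3}\le s<r). \tag{5}$$
In particular, $\gamma$ is simple with probability tending to one, as first proved in [LM].

### 4.2. The local picture is Poisson

For surfaces, the analogous limit was proved in [ALSW].

Let $\nu$ be the invariant measure on lines in $\mathbb R^3$ that gives mass $\pi s^2$ to the lines meeting a ball of radius $s$. Fix a measurable orthonormal frame field on $M$. For $x\in M$, use the Klein model centered at a lift of $x$, magnified by $1/r$. The lifts of $\gamma$ become a set of straight lines $\xi_x(\gamma)$. Define $\xi_x(v)$ similarly, using those lifts of $t\mapsto v(t)$ whose closest approach to the center occurs during $I$.

**Lemma 4.1.** Let $x\ne y$, and let $v$ have law $\mu$. As $L\to\infty$, the pair $(\xi_x(v),\xi_y(v))$ converges in law to two independent Poisson processes of intensity $\nu$.

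*Proof.* Regard the pair as one process on two copies of the space of lines. Take smooth compactly supported functions $\phi_1,\dots,\phi_k\ge0$ on this space. Let
$$H=\sum\phi_1(l_1)\cdots\phi_k(l_k),$$
summed over ordered tuples of distinct lines of the process. By the method of factorial moments, it suffices to prove $\mathbb EH\to\prod_i\int\phi_i\,d\nu$.

For a unit vector $u$ based near $x$ or $y$, let $l(u)$ be its line and $t(u)$ its signed distance from the point of closest approach. With a fixed bump function $\chi$ of integral one, put
$$\Phi_i(u)=\phi_i(l(u))\,r^{-1}\chi(t(u)/r).$$
Then $|I|\int\Phi_i\,d\mu\to\int\phi_i\,d\nu$, and each $C^d$-norm of $\Phi_i$ is polynomially bounded in $L$.

Exponential mixing of all orders [BEG, Theorem 1.1] gives constants $C,c,d$, depending on $k$, such that
$$\Big|\int\prod_i\Phi_i\circ g_{t_i}\,d\mu-\prod_i\int\Phi_i\,d\mu\Big|\le Ce^{-c\min_{i\ne j}|t_i-t_j|}\prod_i\|\Phi_i\|_{C^d}.$$
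Let $H'$ be the integral of $\prod_i\Phi_i(g_{t_i}v)$ over the $\tau$-separated tuples in $I^k$. Since $e^{-c\tau}$ decays faster than any power of $L$,
$$\mathbb EH'\to\prod_i\int\phi_i\,d\nu. \tag{6}$$

It remains to compare $H$ and $H'$. Fix $A$ large enough for the supports of the $\phi_i$. A *visit* is a passage within $Ar$ of $x$ or $y$, at a time within $1$ of $I$. Let $K$ be the number of visits. Distinct visits are separated by a definite time, and $H,H'\le CK^k$.

We have $H=H'$ unless two visits occur within time $2\tau$, or one occurs within time $1$ of an endpoint of $I$. Each visit spends time at least $r$ within $(A+1)r$ of its center. So by (4), this exceptional event has probability
$$O(r^{-2}\cdot Lr^3\cdot\tau r^3)+O(r^2)=O(\tau/L).$$
Among the visits, at least $cK/\tau$ are pairwise $2\tau$ apart. Applying (6) to $2k$ functions of larger support therefore gives $\mathbb EK^{2k}=O(\tau^{2k})$. By Cauchy–Schwarz,
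$$\mathbb E|H-H'|=O\big(\tau^k\sqrt{\tau/L}\big)\to0.\qquad∎$$

**Corollary 4.2.** Let $\mathcal U$ be an event determined by the lines meeting a fixed ball, whose boundary has Poisson probability zero. Then the fraction of the volume of $M$ on which $\xi_x(\gamma)\in\mathcal U$ converges in probability to the Poisson probability of $\mathcal U$.

*Proof.* First replace $\xi_x(\gamma)$ by $\xi_x(v)$, with $v$ of law $\mu$. By Lemma 4.1 and dominated convergence, the mean converges and the variance tends to zero. Convergence in probability persists for laws bounded by $C\mu$, so it holds for the vector $v$ of §4.1.

Outside a set of $x$ of volume $O(\tau r^2)$, the configurations $\xi_x(\gamma)$ and $\xi_x(v)$ differ by $o(1)$ on any fixed ball. Approximating $\mathcal U$ from inside and outside finishes the proof. ∎

### 4.3. The lower bound

Let $\mathcal R$ come from three disjoint circles in $\mathbb R^3/\mathbb Z^3$ parallel to the three axes. It is a rod system by (T4). Take $T$ from Proposition 3.2. Choose $T'>T$ so that no line of $\mathcal R$ is tangent to the sphere of radius $T'$.

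Let $\mathcal U$ be the following event. There is exactly one line in a small neighborhood of each line of $\mathcal R$ meeting $B(0,T')$, and no other line meets that ball. Its Poisson probability is an absolute constant $p>0$.

For large $L$, if $\xi_x(\gamma)\in\mathcal U$ then the lifts of $x$ are $(\mathcal R,T,r)$-sites. By Corollary 4.2, with probability tending to one these $x$ occupy volume at least $\frac p2\operatorname{vol}M$. A maximal $r$-separated set of them has at least $p\operatorname{vol}(M)/(10r^3)$ points. Proposition 3.2 gives the lower bound of Theorem A, since the subtracted term $\operatorname{vol}M$ is negligible.

### 4.4. The upper bound

For simple $\gamma$ we have the following variable-radius form of Viaggi's estimate, with $C$ absolute:
$$\Delta(M,\gamma)\le C\int_M\rho^{-3}. \tag{7}$$

To prove it, smooth $\rho$ along $\gamma$ to obtain a function $a$ with $\rho/20\le a\le\rho/10$ and $|a^{(j)}|\le C_ja^{1-j}$. The tube of radius $a$ is embedded, because points $p,q$ on distinct lifts satisfy $\rho(p),\rho(q)\le d(p,q)$.

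Remove the tube of radius $a/2$. The remaining shell has uniformly bounded geometry at its local scale $a$. In a collar of width comparable to $a$, use a cutoff to interpolate to the product of the boundary metric with an interval. There $|\mathrm{Scal}|\le C\rho^{-2}$, and the volume form changes by a bounded factor. Elsewhere $\mathrm{Scal}=-6$. Now (T2) gives (7).

Put $f_j=\operatorname{vol}\{\rho\le2^{-j}r\}/\operatorname{vol}M$. Then
$$\int_M\rho^{-3}\le\frac{8\operatorname{vol}M}{r^3}\Big(1+\sum_{j\ge1}8^jf_j\Big).$$
For fixed $j$, Corollary 4.2 shows that $f_j$ converges in probability to the chance that a Poisson variable of mean $\pi4^{-j}$ is at least $2$. This chance is less than $5\cdot16^{-j}$.

By (5), the terms with $2^{-j}r<L^{-3}$ all vanish with probability tending to one. The other terms with $j>J$ have total expectation at most $C(M)2^{-J}$. Letting $L\to\infty$ and then $J\to\infty$, we find that $\sum_j8^jf_j\le6$ with probability tending to one. This proves Theorem A. ∎

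## 5. Arbitrary geodesics: proof of Theorem B

### 5.1. Triangulating around $N$ segments

We use two facts from real algebraic geometry. A semialgebraic set has *complexity at most $E$* if it is described by at most $E$ polynomials of degree at most $E$.

**(A1)** [Gu] Given $n$ lines in $\mathbb R^3$ and $D\ge1$, there is a nonzero polynomial $P$ of degree at most $D$ such that each component of $\{P\ne0\}$ meets at most $C_0n/D^2$ of the lines. Here $C_0$ is absolute. There are $O(D^3)$ components, by the Milnor–Thom bound.

**(A2)** [BPR, Chapters 5 and 11; DLS] In $\mathbb R^3$, any union of components of a set of complexity $E$ has complexity $E^{O(1)}$. Given a compact set and $E$ further sets, all of complexity at most $E$, the compact set has a regular cell decomposition into $E^{O(1)}$ cells of complexity $E^{O(1)}$. It can be chosen *compatible* with the further sets: each open cell lies in, or is disjoint from, each of them.

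**Proposition 5.1.** Let $U$ be a simplicial complex made of at most $N$ tetrahedra, each meeting at most $m_0$ others. Let $\gamma\subset U$ be a polygonal link with at most $N$ segments. Suppose each segment lies in one tetrahedron and has an endpoint in its interior. Suppose also that these interior vertices have algebraically independent affine coordinates.

Then $U$ has a regular cell decomposition, refining the given one and containing $\gamma$ as a subcomplex, whose barycentric subdivision has at most $N^{3/2}e^{C\sqrt{\log N}}$ simplices. The constant $C$ depends only on $m_0$.

*Proof.* We may take $N$ large. Put $D=\lceil e^{\sqrt{\log N}}\rceil$. We will cover $U$ by $N^{3/2}D^{O(1)}$ blocks, each meeting only $D^{O(1)}$ segments and $D^{O(1)}$ other blocks.

*Step 1: recursive partition.* This step follows the scheme of Aronov and Sharir [AS]. In each tetrahedron $\sigma$ we build a rooted tree. A node $v$ carries an open set $\Omega_v\subset\sigma$ and a nonzero polynomial $G_v$ vanishing on $\partial\Omega_v$. Let $\mathcal L_v$ be the set of segments meeting $\Omega_v$. At the root, $\Omega$ is the interior of $\sigma$, and $G$ is the product of the four face equations.

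If $\mathcal L_v$ is empty, $v$ is a leaf. Otherwise apply (A1) to the lines of $\mathcal L_v$, and scale the resulting polynomial $P_v$ so that $|P_v|\le1/2$ on $\sigma$. Each component $O$ of $\{P_v\ne0\}$ gives a child $w$, with
$$\Omega_w=\Omega_v\cap O,\qquad G_w=G_vP_v.$$

The depth is at most the least $k$ with $(D^2/C_0)^k>N$. Thus $k=O(\log D)$ and $(D+1)^k\le\sqrt N\,D^{O(1)}$. A segment meets at most $D+1$ children of a node. Summing over all the trees,
$$\sum_v|\mathcal L_v|\le(k+1)N(D+1)^k\le N^{3/2}D^{O(1)}.$$
The number of nodes satisfies a bound of the same form. All the polynomials have degree $D^{O(1)}$.

*Step 2: layers.* For a small $\kappa>0$, chosen later, put $K_v=\{y\in\Omega_v:|G_v(y)|\ge\kappa\}$. This is a union of components of $\sigma\cap\{|G_v|\ge\kappa\}$. So it is compact and has complexity $D^{O(1)}$. Define three kinds of *layer*:

- for a leaf, $\Theta_v=K_v$;
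- for any other node, $\Theta_v=K_v\cap\{|F_v|\le\kappa\}$, where $F_v=G_vP_v$;
- for each tetrahedron, the outer layer $\Theta_\sigma=\sigma\cap\{|F_\sigma|\le\kappa\}$, where $F_\sigma=G_{\rm root}$.

Regard $\sigma$ as the parent of its root, and let $\mathcal L_\sigma$ be the set of its segments. The layers cover $U$.

Within one tetrahedron, incomparable nodes have disjoint layers. If $w$ is a proper descendant of $v$ and their layers meet, then $|G_w|\ge\kappa\ge|F_v|$ at a common point. Since each factor $P$ is at most $1/2$ in absolute value, $w$ must be a child of $v$. Layers of different tetrahedra meet only if both are outer layers.

Let $\mathcal H$ be the graph joining parents to children, and joining tetrahedra that meet. It does not depend on $\kappa$, and its maximum degree is $d=O(D^3)$. Distinct layers meet only if they are adjacent in $\mathcal H$.

Call a segment of $\mathcal L_v$ *exceptional* if $F_v$ vanishes on it. A nonzero polynomial of degree $E$ vanishes at fewer than $\binom{E+3}3$ of the interior vertices, by algebraic independence. So each node has only $D^{O(1)}$ exceptional segments.

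Let $Q_v$ be the finite set of zeros of $F_v$ on the other segments of $\mathcal L_v$, with $Q_v=\varnothing$ for leaves. Then $\sum_v|Q_v|\le N^{3/2}D^{O(1)}$.

*Step 3: blocks.* Choose a continuous function $f:U\to\mathbb R$, affine on each simplex and injective on $\bigcup_vQ_v$. Let $\nu_v$ be counting measure on $f(Q_v)$, and put
$$\mu_v=\sum_u(2d)^{-\operatorname{dist}_{\mathcal H}(u,v)}\,\nu_u .$$
For each $v$ the weights sum to at most $2$. Hence every atom of $\mu_v$ has mass at most $2$, and $\sum_v\mu_v(\mathbb R)\le2\sum_v|Q_v|$. Also $\mu_w\le2d\,\mu_v$ for adjacent $v,w$.

For each $v$, cut $\mathbb R$ at points outside $f(\bigcup_uQ_u)$ into closed intervals of $\mu_v$-mass at most $3$, all but the last having mass at least $1$. The *blocks* are the sets $\Theta_v\cap f^{-1}(J)$ for these intervals $J$.

There are $N^{3/2}D^{O(1)}$ blocks, each of complexity $D^{O(1)}$. Each point lies in $O(1)$ of them. An interval of $v$ has $\mu_w$-mass at most $6d$ for adjacent $w$, so it meets $O(d)$ intervals of $w$. Thus each block meets $D^{O(1)}$ others.

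Now choose $\kappa$ small enough that a nonexceptional segment meets $\Theta_v\cap f^{-1}(J)$ only if it contains a point of $Q_v\cap f^{-1}(J)$. This is possible by compactness. There are at most three such points, each on at most two segments. So each block meets $D^{O(1)}$ segments.

*Step 4: cells.* For a family $\mathcal B$ of blocks with a common point, let $B_{\mathcal B}$ be its intersection. In order of increasing $|\mathcal B|$, use (A2) to decompose $B_{\mathcal B}$. Make the decomposition compatible with $\gamma$, the simplices of $U$, all blocks meeting $B_{\mathcal B}$, and the cells already chosen for proper subfamilies of $\mathcal B$. Since $|\mathcal B|=O(1)$, all sizes and complexities remain $D^{O(1)}$.

For $y\in U$, let $\mathcal B(y)$ be the family of all blocks containing $y$. Retain the open cell of $B_{\mathcal B(y)}$ that contains $y$. By compatibility, the retained cells partition $U$, and every cell chosen at any stage is a union of retained cells. So they form a regular cell complex.

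Each block contains $D^{O(1)}$ retained cells, and each closed cell lies in a block. The barycentric subdivision therefore has $N^{3/2}D^{O(1)}$ simplices. ∎

### 5.2. From cells to volume

Let $M,\gamma,\varepsilon$ be as in Theorem B. Note that $\ell/\varepsilon\ge2$. Put $\eta=\varepsilon/1000$.

*A thick triangulation near $\gamma$.* Choose a maximal $\eta$-separated set in the $\varepsilon/2$-neighborhood of $\gamma$. Move its points one at a time, by at most $\eta/10$, into general position. Keep each at least $c\eta$ from the boundedly many lines and planes spanned by earlier points within $10\eta$.

Near $\gamma$, the Delaunay triangulation $\mathcal T$ of these points is geodesic. After rescaling by $1/\eta$, its tetrahedra lie in a fixed compact family of nondegenerate shapes. In particular, each meets a bounded number of others.

The hyperboloid model gives compatible affine coordinates on the tetrahedra, in which geodesics are straight. So $\gamma$ is a polygon with $N=O(\ell/\varepsilon)$ segments. After subdivision and a small isotopy, it satisfies the hypotheses of Proposition 5.1, with $U$ the union of the tetrahedra it meets.

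Let $U^+$ be the union of the tetrahedra meeting $U$. Extend the cell decomposition of Proposition 5.1 to $U^+$ by keeping the other simplices as cells. Its barycentric subdivision $\mathcal T'$ has
$$n\le N^{3/2}e^{C\sqrt{\log N}}$$
simplices and contains $\gamma$ in its 1-skeleton. On the frontier of $U^+$ it is the ordinary barycentric subdivision of $\mathcal T$.

*A metric.* Remove from $M$ small balls about the vertices of $\mathcal T'$, and thinner tubes about its edges. The result $M'$ is a manifold with corners. Its boundary consists of spherical faces and annular faces.

Each tetrahedron of $\mathcal T'$ leaves a copy of one fixed truncated polyhedron. Fix a metric on that polyhedron which is invariant under the tetrahedral symmetries and is a product near every face and corner. These metrics glue smoothly, and contribute $O(n)$ to $\int|\mathrm{Scal}/6|^{3/2}$.

On the rest $W$ of $M'$, start with the hyperbolic metric rescaled by $1/\eta$. The boundary of $W$ is covered by $O(N)$ unit-size pieces. They are determined by the thick triangulation $\mathcal T$, so they lie in a compact family. By a partition of unity, change the metric near $\partial W$, with uniformly bounded curvature and volume distortion, so that it is a product near the faces and matches the fixed metrics on the polyhedra. Altogether,
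$$\int_{M'}|\mathrm{Scal}/6|^{3/2}\le\operatorname{vol}M+Cn.$$

*Comparison.* Double $M'$ along its spherical faces. The result $M''$ has toral boundary, so (T2) gives
$$v_3\|M''\|\le2\operatorname{vol}M+2Cn.$$
Fill back the doubled tubes of all edges not in $\gamma$. The filled manifold is obtained from the exterior of $\gamma$ by removing balls, then doubling along their boundary spheres and along meridional annuli. It splits along spheres and incompressible tori into two copies of that exterior and pieces of zero simplicial volume. The latter are copies of $S^2\times S^1$ and products of planar surfaces with circles.

By (T1), $\|M''\|\ge2\|M\setminus\gamma\|$. Hence $\Delta(M,\gamma)\le Cn$, which proves Theorem B. ∎

## 6. Exponential growth: proof of Theorem C

### 6.1. The upper bound

Fix a sufficiently small Margulis constant. If $\gamma$ lies in the thin part, it is the core of a Margulis tube and has an embedded tube of radius $1/2$. Then $\Delta\le C\ell$ by [V].

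Otherwise, every $x\in\gamma$ is within $\ell/2$ of the thick part. Suppose a nontrivial deck transformation moves a lift of $x$ by a small amount $\delta$. By the pigeonhole principle, some power with exponent at most $\delta^{-1/2}$ has rotation angle $O(\sqrt\delta)$. That power moves the lift by at most $\sqrt\delta$.

An isometry of complex length $l+i\theta$ moves a point at distance $s$ from its axis by the amount $d$ given by
$$\sinh^2(d/2)=\sinh^2(l/2)\cosh^2s+\sin^2(\theta/2)\sinh^2s.$$
So the chosen power moves every point within $\ell/2$ of the lift by $O(\sqrt\delta\,e^{\ell/2})$. Since one of these points is thick, $\delta\ge ce^{-\ell}$. Theorem B with $\varepsilon=c'e^{-\ell}$ gives both the finiteness of $F$ and the upper bound.

### 6.2. Simple geodesics with two deep cusp excursions

Let $\omega=e^{2\pi i/3}$ and $\zeta=2\sqrt{-3}$. Riley's figure-eight knot group $\Gamma_8\subset\mathrm{PSL}_2(\mathbb Z[\omega])$ is generated by
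$$A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}.$$
The stabilizer of $\infty$ is the translation lattice $\Lambda=\mathbb Z+\mathbb Z\zeta$ (see [MR]). The horoball above height $1$ covers an embedded cusp of $M_8=\mathbb H^3/\Gamma_8$. The group contains
$$W=A^{-1}BAB^{-1}=\begin{pmatrix}0&\omega\\-\omega^2&1-\omega\end{pmatrix}.$$

For a large integer $k$, put $a=k+\zeta$ and $b=1+k\zeta$. Define
$$g=\begin{pmatrix}1&a\\0&1\end{pmatrix}W\begin{pmatrix}1&b\\0&1\end{pmatrix}W^{-1}=\begin{pmatrix}1-\omega ab&a\\-\omega b&1\end{pmatrix}\in\Gamma_8 .$$
Let $\gamma_k$ be the image of its axis. The trace $t=2-\omega ab$ satisfies
$$t^2-4=\omega^2abq,\qquad q=2-11k+(k^2+2)\zeta .$$

The next lemma uses an arithmetic obstruction to crossings, in the spirit of [CR].

**Lemma 6.1.** There is an even integer $m>0$ such that $\gamma_k$ is simple for all large $k\equiv-1\pmod m$.

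*Proof.* Regard $P=abq$ as a polynomial in $k$, and let bars conjugate coefficients. The roots of $ab$ and $\bar a\bar b$ are four distinct purely imaginary numbers. At imaginary $k$, both $q$ and $\bar q$ have real part $2$. A common root of $q$ and $\bar q$ would need $11k=2$ and $k^2=-2$. So $P$ and $\bar P$ have no common root.

Write $P=P_1+P_2\omega$ with $P_i\in\mathbb Z[k]$. Then the ideal $(P_1,P_2)$ contains a positive even integer $m$.

We have $P(-1)=-(1-\zeta)^2(13+3\zeta)$. The factors $1-\zeta$ and $13+3\zeta$ have norms $13$ and $277$, which are split primes. So no rational prime divides $P(-1)$. If $k\equiv-1\pmod m$, a rational prime dividing $P(k)$ would divide $m$, and hence $P(-1)$. Thus $t^2-4$ is a primitive vector of the lattice $\mathbb Z[\omega]$.

Suppose the axes of $g$ and a conjugate $g'$ cross at an angle $\theta\in(0,\pi)$. Then
$$2\operatorname{tr}(gg')-t^2=\pm(t^2-4)\cos\theta .$$
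Primitivity forces $\cos\theta\in\mathbb Z$, so $\cos\theta=0$. But then $2$ divides $t^2-4$, a contradiction. ∎

From now on $k$ lies in this progression. The fixed points of $g$ are
$$z_-=\frac{1+O(k^{-2})}{\omega b},\qquad z_+=a-z_- .$$
Also $W^{-1}(z)=z_0-1/(\omega z)$ for a constant $z_0$. So, up to errors $O(1/k)$, the geodesic $\gamma_k$ has a lift with endpoints $0,a$ and a lift with endpoints $z_0,z_0-b$.

These semicircles have different radii, so they give different cusp excursions. Their parts above height $1$ have total length $4\log k+O(1)$. The translation length of $g$ is also $4\log k+O(1)$. Therefore
$$\ell(\gamma_k)=4\log k+O(1),$$
and every lift other than the $\Lambda$-translates of these two has bounded height.

### 6.3. The excursions contain many sites

For $s$ in a compact subinterval of $(0,1/2)$, put
$$\sigma_1=\sqrt{1-4s^2},\qquad\sigma_2=\sqrt{1-s^2/3},\qquad(\alpha,\beta)=\tfrac k2(\sigma_1,\sigma_2)\in\mathbb R^2/\mathbb Z^2.$$
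At height $sk$, up to errors $O(1/k)$, the two semicircles pass through the points $\frac a2\pm\frac12\sigma_1a$ and $z_0-\frac b2\pm\frac12\sigma_2b$.

Put $c_0=(1+\zeta)/2$, and recall that $k$ is odd. At heights $sk+y$ with $y$ bounded, the preimage of $\gamma_k$ is $O(1/k)$-close in $C^1$ to the $\Lambda$-translates of the graphs of
$$y\mapsto c_0\pm\big(\alpha+\tfrac12\sigma_1'y+\tfrac12\sigma_1\zeta\big),\qquad y\mapsto z_0+c_0\pm\big((\beta+\tfrac12\sigma_2'y)\zeta+\tfrac12\sigma_2\big).$$
Call this union of lines $\mathcal R(s,\alpha,\beta)\subset\mathbb C\times\mathbb R$. Its four directions are pairwise nonparallel and span.

The ratio $\sigma_1'/\sigma_2'=12\sigma_2/\sigma_1$ is strictly increasing in $s$. Choose $s_0$ where it is rational. Then $\mathcal R(s_0,\alpha,\beta)$ is triply periodic for all $\alpha,\beta$.

The first two families of lines are disjoint because $0<\sigma_1<1$. The last two are disjoint because $0<\sigma_2<1$. A line of the first kind meets one of the second only if the closed curve $y\mapsto(\alpha,\beta)+\frac y2(\sigma_1',\sigma_2')$ passes through one of four fixed points of $\mathbb R^2/\mathbb Z^2$. Choose $(\alpha_0,\beta_0)$ so that it does not.

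By (T4), $\mathcal R=\mathcal R(s_0,\alpha_0,\beta_0)$ is a rod system, once we place the origin at a point $(p,0)$ off its lines. Take $T$ from Proposition 3.2, and put $r=1/(s_0k)$.

There is a small product neighborhood $J\times V$ of $(s_0,(\alpha_0,\beta_0))$, independent of $k$, with the following property. For large $k$, the point $(p,sk)\in\mathbb H^3$ is an $(\mathcal R,T,r)$-site whenever $s\in J$ and $(\alpha,\beta)\in V$.

Choose $s_1\in J$ where $\sigma_1'/\sigma_2'$ is irrational. The linear flow on $\mathbb R^2/\mathbb Z^2$ with velocity $\frac12(\sigma_1',\sigma_2')(s_1)$ is minimal. So there is $T_0$ such that every orbit segment of duration $T_0$ enters a fixed compact subset of $V$.

As a function of the height $u=sk$, the point $(\alpha,\beta)$ moves with velocity $\frac12(\sigma_1',\sigma_2')(u/k)$. Hence, for a small fixed $\eta>0$, every interval of length $T_0$ in $[(s_1-\eta)k,(s_1+\eta)k]$ contains the height of a site.

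This gives at least $ck$ sites above $p$, with heights at least $1$ apart. They lie in distinct $\Gamma_8$-orbits. Since the shortest vector of $\Lambda$ has length $1$, the union of their orbits is $3r/4$-separated, provided $J$ is small.

### 6.4. Closing the cusp

Fix $k$. By [Th], there are closed hyperbolic Dehn fillings $M_j$ converging geometrically to $M_8$, with $\operatorname{vol}M_j<\operatorname{vol}M_8<2.03$. The geodesics $\gamma_{k,j}\subset M_j$ corresponding to $\gamma_k$ converge smoothly to it.

For large $j$ they are simple. The finitely many orbits of sites also persist, since our chart and separation estimates were strict. Proposition 3.2 gives
$$\Delta(M_j,\gamma_{k,j})\ge c'k-2.03,\qquad\ell(\gamma_{k,j})=4\log k+O(1).$$
As $k$ ranges over an arithmetic progression, $F(L)\ge c\,e^{L/4}$ for all large $L$. This proves Theorem C. ∎

Since $M_j\setminus\gamma_{k,j}$ is a Dehn filling of $M_8\setminus\gamma_k$, we also get $\operatorname{vol}(M_8\setminus\gamma_k)\ge c\,e^{\ell(\gamma_k)/4}$. So exponential growth already occurs within the figure-eight knot complement.
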